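\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}

\title{Polynomial removal for ordered forests is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm can decide whether a given ordered graph $H$ has a polynomial removal lemma, even if $H$ is a forest whose components are stars and paths with three edges. Thus the characterization conjectured by Gishboliner and Tomon is false, and no computable criterion can replace it. We also show that when the removal lemma is polynomial, its exponent is not bounded by any computable function of $|V(H)|$.
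\end{abstract}

\section{Introduction}

An $n$-vertex graph $G$ is \emph{$\eps$-far} from being $H$-free if no set of fewer than $\eps n^2$ edges meets all copies of $H$ in $G$. The removal lemma, which goes back to Ruzsa and Szemer\'edi \cite{RS}, says that such a graph has at least $\delta n^{|V(H)|}$ copies of $H$, with $\delta>0$ depending only on $H$ and $\eps$. The general bounds on $\delta$ are very weak, and much work has gone into determining the patterns $H$ for which $\delta$ is polynomial in $\eps$; see the survey \cite{GS_survey}. For a single forbidden pattern the answer has tended to be simple. For instance, Alon \cite{Alon} showed that a graph has a polynomial removal lemma exactly when it is bipartite, and there are similarly explicit criteria for digraphs \cite{AS} and for uniform hypergraphs \cite{GS_hyper}.

This paper concerns \emph{ordered graphs}, whose vertex sets are linearly ordered. A copy of $H$ in $G$ is now an increasing map $V(H)\to V(G)$ which sends edges to edges. Let $\delta_H(\eps)$ be the infimum of the number of copies of $H$ divided by $|V(G)|^{|V(H)|}$, over all ordered graphs $G$ which are $\eps$-far from being $H$-free. The \emph{removal exponent} of $H$ is
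\[
\kappa(H):=\inf\{c>0:\ \delta_H(\eps)\ge \eps^c\text{ for all sufficiently small }\eps\},
\]
and $H$ has a \emph{polynomial removal lemma} if $\kappa(H)<\infty$.

Alon, Ben-Eliezer and Fischer \cite{ABF} proved that $\delta_H(\eps)>0$, and asked when polynomial bounds hold for ordered graphs. Gishboliner and Tomon \cite{GT} answered this for induced copies. For the non-induced problem, they conjectured that $\kappa(H)<\infty$ if and only if the ordered core\footnote{This is the smallest subgraph of $H$ to which $H$ has an order-preserving homomorphism. In particular, the ordered core of a forest is a forest.} of $H$ is a forest. They proved the ``only if'' direction and reduced the other direction to the case where $H$ itself is a forest. Gishboliner and \v{S}imi\'c \cite{GSim} then confirmed the conjecture for ordered matchings. Our main result shows that the problem has no effective answer at all.

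\begin{theorem}\label{thm:main}
There is no algorithm which, given an ordered forest $H$, decides whether $H$ has a polynomial removal lemma. This remains true if every component of $H$ is required to be a star or a path with three edges.
\end{theorem}

In particular, the Gishboliner--Tomon conjecture is false; an explicit counterexample appears in Section~\ref{sec:remarks}. For matchings on $t$ vertices, the exponent obtained in \cite{GSim} is $O(t^2)$. For forests, no bound of this kind is possible even among those which do have a polynomial removal lemma.

\begin{theorem}\label{thm:exponent}
For every computable function $f:\mathbb N\to\mathbb N$, there is an ordered forest $H$ such that $f(|V(H)|)<\kappa(H)<\infty$.
\end{theorem}

Polynomial removal was recently shown to fail for ordered binary matrices \cite{OpenAI,Wang}. Those examples rely on the fact that changing entries can create new copies, which cannot happen when edges are only deleted. An undecidability result for asymmetric removal appears in \cite{SWYZ}, but there the input is a Turing machine enumerating a family of graphs. In Theorem~\ref{thm:main} the input is a single finite graph.

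The idea of the proof is that an ordered forest can simulate a communication network. Each node of the network becomes an interval of $H$, and the message at that node is the initial string of digits shared by the positions of the vertices of this interval. If the network has a good linear code, we build a graph in which agreement on some digits forces agreement on further digits, so that copies of $H$ are rare. The main difficulty is the converse: from an arbitrary graph with few copies of $H$ we have to extract a code. We do this by trying to pull apart the vertices of each interval, and showing that if this always fails, then their digits form an approximate code.

The lower bound uses Behrend's sphere argument \cite{Behrend}; Pettie and Tardos \cite{PT} earlier combined that argument with lexicographic orders in the Tur\'an problem for ordered forests. The upper bound uses the multi-scale cleaning of \cite{GSim} as one step. Undecidability for network codes and entropy functions is due to K\"uhne and Yashfe \cite{KY}, Li \cite{Li} and Yashfe \cite{Yashfe}. We need a variant of the results of \cite{KY,Yashfe}, for which we include a direct proof.

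\section{Proof of Theorems \ref{thm:main} and \ref{thm:exponent}}\label{sec:setup}

A \emph{network} $\cN$ has a finite, linearly ordered set of nodes. The first $k\ge1$ nodes are the \emph{sources}. The last node $z$ is the \emph{sink}, and is not a source. Every non-source node $v$ comes with two nonempty sets $P^-(v),P^+(v)$ of earlier nodes, and with a possibly empty set $Q(v)\subseteq P^-(v)$. Informally, the message at $v$ must be computable from each of $P^-(v)$ and $P^+(v)$, and independent of the message at each node of $Q(v)$. Throughout, $\sigma$ denotes a sign in $\{-,+\}$.

Let $\eta>0$. A \emph{linear solution with loss $\eta$} consists of an integer $D\ge1$ and, for each node $v$, a space $W_v$ of rational linear forms in $\xi=(\xi_1,\dots,\xi_k)\in(\mathbb Q^D)^k$, such that:
\begin{enumerate}[label=(L\arabic*),nosep]
\item the space of the $i$th source is spanned by the $D$ entries of $\xi_i$;
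\item for every non-source $v$, we have $W_v\subseteq\sum_{u\in P^\sigma(v)}W_u$ for both $\sigma$, and $W_v\cap W_u=0$ for all $u\in Q(v)$;
\item $\dim W_z\ge(1-\eta)D$, and $W_z\cap W_s=0$ for every source $s$.
\end{enumerate}
Write $h$ for Shannon entropy and $I$ for mutual information. An \emph{entropic solution with loss $\eta$} consists of a real number $N>0$ and finitely-valued random variables $Z_v$, such that:
\begin{enumerate}[label=(E\arabic*),nosep]
\item $h(Z_s)\le N$ for every source $s$;
\item for every non-source $v$, the variable $Z_v$ is a function of $(Z_u)_{u\in P^\sigma(v)}$ for both $\sigma$, and $I(Z_u;Z_v)\le\eta N$ for all $u\in Q(v)$;
\item $h(Z_z)\ge(1-\eta)N$.
\end{enumerate}

\begin{theorem}\label{thm:network}
From a network $\cN$ one can compute an ordered forest $H=H(\cN)$, whose components are stars and paths with three edges, such that the following holds for every $\eta>0$.
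\begin{enumerate}[label=(\alph*),nosep]
\item If $\cN$ has a linear solution with loss $\eta$, then $\kappa(H)\ge1/\eta$.
\item If $\cN$ has no entropic solution with loss $\eta$, then $\kappa(H)<\infty$.
\end{enumerate}
\end{theorem}

Kharlampovich \cite{Kh} constructed a finitely presented solvable group $\Gamma$ whose word problem is undecidable. Fix a finite presentation of $\Gamma$.

\begin{theorem}\label{thm:word}
From a word $w$ in the generators of $\Gamma$ and their inverses, one can compute a network $\cN_w$ with the following properties. If $w\ne1$ in $\Gamma$, then $\cN_w$ has a linear solution with loss $\eta$ for every $\eta>0$. If $w=1$ in $\Gamma$, then for some $\eta>0$ it has no entropic solution with loss $\eta$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:exponent}]
Put $H_w:=H(\cN_w)$. By Theorems \ref{thm:network} and \ref{thm:word}, $\kappa(H_w)<\infty$ if and only if $w=1$. This proves Theorem~\ref{thm:main}.

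Suppose that Theorem~\ref{thm:exponent} fails for $f$. Given $w$, compute $\eta:=1/(f(|V(H_w)|)+1)$. If $\cN_w$ has a linear solution with loss $\eta$, then $\kappa(H_w)>f(|V(H_w)|)$, so $\kappa(H_w)=\infty$ and $w\neq1$. Conversely, such a solution exists if $w\ne1$. We can therefore search in parallel for such a solution and for a derivation of $w=1$ from the relators. Exactly one search succeeds, and this solves the word problem of $\Gamma$, a contradiction.
\end{proof}

We now construct $H(\cN)$. We begin with a forest $F$ whose vertex set is partitioned into linearly ordered \emph{blocks}. These are:
\begin{itemize}[nosep]
\item a \emph{main block} $B_v$ for each node $v$;
\item a \emph{partner block} $B'_s$ for each source $s$;
\item two blocks $A_{v,\sigma,u}$ and $A'_{v,\sigma,u}$ for each non-source $v$, sign $\sigma$ and $u\in P^\sigma(v)$. We call these the \emph{pads} of $(v,\sigma)$.
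\end{itemize}
Every block $B$ has a first vertex $B^-$ and a different last vertex $B^+$. Its other vertices are called \emph{inner}. They are created below, and are placed between $B^-$ and $B^+$ in any order.

A \emph{splitter} from a block $B$ to a pair of blocks $(A,A')$ consists of two paths, one for each $\sigma$. The path of sign $\sigma$ is $x,A^\sigma,(A')^\sigma,x'$, where $x,x'$ are new inner vertices of $B$. The edges of $F$ are as follows.
\begin{enumerate}[label=(F\arabic*),nosep]
\item For each source $s$, there is a splitter from $B_z$ to $(B_s,B'_s)$.
\item For each $(v,\sigma,u)$ as above, there is a splitter from $B_u$ to $(A_{v,\sigma,u},A'_{v,\sigma,u})$.
\item For each non-source $v$ and sign $\sigma$, the vertex $B_v^\sigma$ is joined to a new inner vertex in each pad of $(v,\sigma)$. Also, any two pads of $(v,\sigma)$ are joined by an edge between two new inner vertices.
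\item For each non-source $v$ and $u\in Q(v)$, the vertex $B_v^-$ is joined to a new inner vertex of $B_u$.
\end{enumerate}
Every inner vertex is a leaf, no vertex is isolated, and no edge lies inside a block.

To obtain $H$, arrange the blocks one after another in any order, and insert two \emph{markers} between every two consecutive blocks. A marker is an edge on two new consecutive vertices. Every component of $H$ is a star (possibly a single edge) or a path with three edges. Put $t:=|V(H)|$.

\section{Proof of Theorem \ref{thm:network}(a)}

Fix a linear solution with loss $\eta$, and put $D_v:=\dim W_v$. As $z$ is the last node, we may shrink $W_z$ and assume that $D_z\le D$. Let $L_v$ be an integer $D_v\times kD$ matrix whose rows form a basis of $W_v$. For a source, take the coordinate projection. Let $\widehat L_z$ be $L_z$ extended by zero rows to $D$ rows.

Let $T,d,K$ be positive integers. In this section, implicit constants may depend on everything except $K$ and the size of the graph being constructed. For each \emph{round} $\tau\in[T]$, take a matrix of variables $\xi(\tau)$ of size $kD\times d$, and a matrix of variables $\alpha_{v,\sigma,u}(\tau)$ of size $D_u\times d$ for each $(v,\sigma,u)$. Stack all of these into one $R\times d$ matrix $X$, and note that $R$ does not depend on $d$ or $K$. With $\xi(0):=0$, define the \emph{value} of each block in round $\tau$ by
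\begin{align*}
B_v&:\ L_v\xi(\tau), & B'_s&:\ \widehat L_z\xi(\tau-1)-L_s\xi(\tau),\\
A_{v,\sigma,u}&:\ \alpha_{v,\sigma,u}(\tau), & A'_{v,\sigma,u}&:\ L_u\xi(\tau)-\alpha_{v,\sigma,u}(\tau).
\end{align*}
The $T$ values of a block $B$, stacked in order, form a matrix $\Lambda_BX$, where $\Lambda_B$ is an integer matrix with $r_B$ rows, say. Call two blocks \emph{adjacent} if $F$ has an edge between them.

\begin{claim}\label{cl:rank}
If $B,B'$ are adjacent, then the rows of $\Lambda_B$ and $\Lambda_{B'}$ together have rank at least $r_B+r_{B'}-(\eta T+1)D$.
\end{claim}
\begin{proof}
If one of the blocks is a pad, the rows are independent, since each pair of pads has its own variables $\alpha$ and each $L_u$ has independent rows. They are independent for the pairs in (F4) by (L2), and for $(B_s,B_z)$ and $(B'_s,B_z)$ by (L3). For $(B_s,B'_s)$ there are $2DT$ rows, and by (L3) their rank is $DT+D_z(T-1)\ge 2DT-(\eta T+1)D$.
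\end{proof}

As $X$ ranges over $[K]^{R\times d}$, the matrix $XX^{\mathsf T}$ takes $O(K^{2R^2})$ values. So there is a set $\Xi\subseteq[K]^{R\times d}$ of size $\Omega(K^{Rd-2R^2})$ on which $XX^{\mathsf T}$ is constant. Let $U_B:=\{\Lambda_BX:X\in\Xi\}$, so that $|U_B|=O(K^{r_Bd})$. Order $U_B$ lexicographically, reading the matrices row by row, and hence round by round.

We define an ordered graph $G$ on $n$ vertices. It has one part for each block and one part for each vertex of a marker, ordered as in $H$. All parts have the same size, a multiple of every $t|U_B|$. The two parts of each marker are completely joined. The part of a block $B$ is divided into equal intervals, indexed in order by $U_B$. For all adjacent blocks $B,B'$ and all $X\in\Xi$, we completely join the interval $\Lambda_BX$ of $B$ to the interval $\Lambda_{B'}X$ of $B'$.

\begin{claim}\label{cl:far}
$G$ is $\eps$-far from being $H$-free for some $\eps=\Theta(K^{-(\eta T+1)Dd-2R^2})$.
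\end{claim}
\begin{proof}
Choose $X\in\Xi$ uniformly. Map each block $B$ increasingly onto a random $|B|$-subset of the interval $\Lambda_BX$, and map each marker vertex to a random vertex of its part. The result is a copy of $H$. Let $B,B'$ be adjacent, and let $r$ be the rank in Claim~\ref{cl:rank}. At most $K^{(R-r)d}$ matrices $X$ give any particular pair $(\Lambda_BX,\Lambda_{B'}X)$. So a fixed edge between the parts of $B$ and $B'$ is used with probability
\[
O\left(\frac{K^{(R-r)d}}{|\Xi|}\cdot\frac{|U_B||U_{B'}|}{n^2}\right)=O\left(\frac{K^{(\eta T+1)Dd+2R^2}}{n^2}\right).
\]
An edge between marker parts is used with probability $O(n^{-2})$. The claim follows from the union bound.
\end{proof}

\begin{claim}\label{cl:parts}
Every copy of $H$ in $G$ maps each block into its own part.
\end{claim}
\begin{proof}
Call the boundary between the two parts of a marker a \emph{gap}. An edge between marker parts passes over exactly one gap, and every other edge of $G$ passes over at least two. The images of different markers pass over different gaps, and there are as many gaps as markers. Hence each marker is mapped to its own two parts.

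A vertex $x$ of a block $B$ is therefore mapped to the part of $B$ or to a marker part next to it. But $x$ has a neighbour in another block, and the image of this edge passes over at least two gaps. So $x$ is not mapped to a marker part.
\end{proof}

The next lemma is where the order is used in an essential way.

\begin{lemma}\label{lem:rigid}
Every copy of $H$ in $G$ maps each block into a single interval.
\end{lemma}
\begin{proof}
For a vertex $x$ in a block $B$, let $Y_x\in U_B$ be the index of the interval containing its image, and let $Y_x(\tau)$ be the portion of $Y_x$ belonging to round $\tau$. The matrices $Y_x$ are weakly increasing along each block. Say that $B$ is \emph{settled} in round $\tau$ if all $Y_x$, $x\in B$, agree in rounds $1,\dots,\tau$. We then write $Y_B(\tau)$ for the common value. By the lexicographic order, it suffices to check this agreement for $B^-$ and $B^+$.

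We use the following observation. Let $M_1,\dots,M_p$ be matrices with $R$ columns. Call $Y_1,\dots,Y_p$ \emph{pairwise realized} if for all $i,j$ there is $X\in\Xi$ with $Y_i=M_iX$ and $Y_j=M_jX$. In this case,
\begin{equation}\label{eq:gram}
\textstyle\sum_iC_iM_i=0\quad\Longrightarrow\quad\sum_iC_iY_i=0
\end{equation}
for any real matrices $C_i$ of suitable sizes. Indeed, let $G_0$ be the common value of $XX^{\mathsf T}$. Then $Y_iY_j^{\mathsf T}=M_iG_0M_j^{\mathsf T}$ for all $i,j$. So $Y:=\sum_iC_iY_i$ satisfies $YY^{\mathsf T}=0$, and hence $Y=0$. Below, each $M_i$ is the matrix defining the value of some block in some round.

Suppose that all blocks are settled in round $\tau-1$, which is vacuous for $\tau=1$. Consider the splitter from $B_z$ to $(A,A')=(B_s,B'_s)$. The three edges of its path of sign $\sigma$ show that $Y_{A^\sigma}(\tau)$, $Y_{(A')^\sigma}(\tau)$ and $Y_{B_z}(\tau-1)$ are pairwise realized, where the last matrix is taken to be zero if $\tau=1$. By \eqref{eq:gram}, the sum of the first two is the third, extended by zero rows. This sum does not depend on $\sigma$, so
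\[
\big(Y_{A^+}(\tau)-Y_{A^-}(\tau)\big)+\big(Y_{(A')^+}(\tau)-Y_{(A')^-}(\tau)\big)=0.
\]
Both differences are lexicographically nonnegative, because the earlier rounds agree. Hence both vanish, and $B_s,B'_s$ are settled in round $\tau$.

Let $\xi'$ be obtained by stacking the matrices $Y_{B_s}(\tau)$ over the sources $s$. We show by induction on $v$ that $B_v$ is settled in round $\tau$, with $Y_{B_v}(\tau)=L_v\xi'$. This holds for the sources. Let $v$ be another node, and fix $\sigma$. For $u\in P^\sigma(v)$, the block $B_u$ is already settled in round $\tau$. The argument just given, applied to the splitter in (F2), shows that its two pads are settled in round $\tau$ and that
\[
Y_{A_{v,\sigma,u}}(\tau)+Y_{A'_{v,\sigma,u}}(\tau)=Y_{B_u}(\tau)=L_u\xi'.
\]
By (L2), we can write $L_v=\sum_{u\in P^\sigma(v)}C_uL_u$. By (F3), the matrix $Y_{B_v^\sigma}(\tau)$ and the matrices $Y_A(\tau)$ of all pads $A$ of $(v,\sigma)$ are pairwise realized. So \eqref{eq:gram} gives
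\[
Y_{B_v^\sigma}(\tau)=\sum_{u\in P^\sigma(v)}C_u\big(Y_{A_{v,\sigma,u}}(\tau)+Y_{A'_{v,\sigma,u}}(\tau)\big)=L_v\xi'.
\]
As this holds for both signs, $B_v$ is settled in round $\tau$. Thus all blocks are settled in every round.
\end{proof}

For a source $s$ we have $|U_{B_s}|\ge|\Xi|/K^{(R-DT)d}=\Omega(K^{DTd-2R^2})$. By Lemma~\ref{lem:rigid}, every copy maps $B_s^-$ and $B_s^+$ into the same interval, so $G$ has $O(K^{-DTd+2R^2}n^t)$ copies of $H$. Comparing with Claim~\ref{cl:far} and letting $K\to\infty$, we get
\[
\kappa(H)\ge\frac{DTd-2R^2}{(\eta T+1)Dd+2R^2}.
\]
Letting $d\to\infty$ and then $T\to\infty$ gives $\kappa(H)\ge1/\eta$. \qed

\section{Proof of Theorem \ref{thm:network}(b)}

Assume that $\cN$ has no entropic solution with loss $\eta$. The following definitions apply to $F$, and to any other graph partitioned into ordered blocks. A \emph{placement} is a map from the vertex set to $[n]$ which is strictly increasing on each block. An \emph{$\eps$-packing} is a family $\cF$ of at least $\eps n^2$ placements such that, for every edge $xy$, the pairs $(\varphi(x),\varphi(y))$ with $\varphi\in\cF$ are distinct. A placement $\psi$ is \emph{generated} by $\cF$ if for every edge $xy$, some member of $\cF$ agrees with $\psi$ on both $x$ and $y$. If $x$ is not isolated, then at most $n$ members of a packing take any given value at $x$.

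\begin{proposition}\label{prop:partite}
There are $K\geq 2$ and $C$ such that the following holds. If $\eps\le1/2$ and $n\ge\eps^{-C}$ is a power of $K$, then every $\eps$-packing of $F$ generates at least $\eps^Cn^{|V(F)|}$ placements.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:network}(b), assuming Proposition \ref{prop:partite}]
Let $G$ be an ordered graph on $[n]$ which is $\eps$-far from being $H$-free, with $\eps$ small. If $n$ is at most a fixed power of $1/\eps$, then a single copy of $H$ is enough, so assume otherwise. By adding isolated vertices, which changes $\eps$ and $n$ by constant factors and creates no copies, we may assume that $n$ is a power of $K$. A maximal family of edge-disjoint copies of $H$ has size at least $\eps n^2/t$.

Let $q$ be the least power of $K$ with $q\ge8t/\eps$, and divide $[n]$ into equal intervals $I_1<\dots<I_q$. A pair $(a,b)$ with $a<b$ is \emph{dense} if there are at least $n^2/q^3$ edges between $I_a$ and $I_b$. An edge between $I_a$ and $I_b$ is \emph{wide} if there is a dense pair $(a',b')$ with $a<a'<b'<b$. At most $2n^2/q$ edges lie inside intervals or in pairs which are not dense. For each value of $a+b$, at most one dense pair $(a,b)$ contains edges which are not wide. So at most $4n^2/q$ edges are not wide.

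Consequently, at least $\eps n^2/(2tq^t)$ of our copies use only wide edges and agree, for every vertex of $H$, on the interval containing its image. Their restrictions to $F$ form a packing, which generates $\mathrm{poly}(\eps)n^{|V(F)|}$ placements. Each of these sends edges to edges, and keeps every vertex in its interval. For each marker, fix a dense pair nested strictly inside the pair of intervals of that marker. Any generated placement, together with any choice of one edge from each of these dense pairs, gives a copy of $H$. So $G$ has $\mathrm{poly}(\eps)n^t$ copies of $H$.
\end{proof}

It remains to prove Proposition~\ref{prop:partite}. Let $n$ be a power of $K$. The \emph{cells of level $j$} are the $K^j$ intervals of length $n/K^j$ which partition $[n]$. Each is divided into $K$ cells of level $j+1$, its \emph{children}, numbered $0,\dots,K-1$ from left to right. For $j\ge0$, the \emph{$j$th digit} of $b\in[n]$ is the number of the child of its level-$j$ cell which contains $b$.

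Let $E\subseteq[n]^2$ and $\delta>0$. Call $b'$ an \emph{$E$-neighbour} of $a$ if $(a,b')\in E$. Level $j$ is \emph{blocked} for $(a,b)\in E$ if some child of the level-$j$ cell of $b$ contains fewer than $\delta n$ $E$-neighbours of $a$.

\begin{lemma}\label{lem:spread}
If $K^M\le n$, then at most $(\delta K^M+e^{-\ell/K})n^2$ pairs in $E$ have $\ell$ or more blocked levels $j<M$.
\end{lemma}
\begin{proof}
Fix $a$, and call a cell \emph{light} if it contains fewer than $\delta n$ $E$-neighbours of $a$. At most $\delta K^Mn$ of these neighbours lie in light cells of level $M$. The others lie in no light cell of level at most $M$. Now expose the digits of a uniformly random $b\in[n]$ one at a time. Whenever the current cell has a light child, we enter a light child with probability at least $1/K$. So the probability of passing $\ell$ such cells without entering a light one is at most $(1-1/K)^\ell\le e^{-\ell/K}$.
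\end{proof}

The next lemma is a form of the matching argument of Gishboliner and \v{S}imi\'c \cite{GSim}. As there, we clean one block at a time and then undo the cleaning steps in reverse.

\begin{lemma}\label{lem:leaves}
Let $F_0$ be a graph on at most $t\le K$ vertices, partitioned into ordered blocks, with no edge inside a block. Suppose that one block consists of a single non-isolated vertex $c$, and that all other vertices have degree one. There is $C_0=C_0(t,K)$ such that if $\gamma\le1/2$ and $n\ge\gamma^{-C_0}$ is a power of $K$, then every $\gamma$-packing of $F_0$ generates at least $\gamma^{C_0}n^{|V(F_0)|}$ placements.
\end{lemma}
\begin{proof}
Put $\ell:=\lceil K\ln(4t/\gamma)\rceil$, $M:=t\ell$ and $\delta:=\gamma/(4tK^M)$. Note that $K^M$ and $1/\delta$ are polynomial in $1/\gamma$. Let $\cF_0$ be the packing, and let $B_1,\dots,B_r$ be the blocks other than $\{c\}$. Given $\cF_{i-1}$, for each $x\in B_i$ with neighbour $y$ put $E_x:=\{(\varphi(y),\varphi(x)):\varphi\in\cF_{i-1}\}$. Let $\cF_i$ consist of those $\varphi\in\cF_{i-1}$ for which each of these pairs has fewer than $\ell$ blocked levels below $M$. By Lemma~\ref{lem:spread}, $|\cF_r|\ge\gamma n^2/2$.

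Let $\psi$ be generated by $\cF_i$. Some level $j<M$ is not blocked for any of the pairs $(\psi(y),\psi(x))$, $x\in B_i$. Move the $m$th vertex $x$ of $B_i$ to any $E_x$-neighbour of $\psi(y)$ in the $m$th child of the level-$j$ cell of $\psi(x)$. This preserves the order within $B_i$. So there are at least $(\delta n)^{|B_i|}$ placements generated by $\cF_{i-1}$ which agree with $\psi$ outside $B_i$.

Starting from one $\varphi\in\cF_r$ and applying this for $i=r,\dots,1$, we obtain $(\delta n)^{|V(F_0)|-1}$ placements generated by $\cF_0$ which agree with $\varphi$ at $c$. The members of $\cF_r$ take at least $\gamma n/2$ values at $c$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:partite}]
Choose $\theta>0$ small in terms of $\cN$ and $\eta$, then $K$ large in terms of $\theta$, and then $C_1$ large in terms of $K$. Put
\[
N:=\lceil C_1\ln(1/\eps)\rceil,\qquad M:=(k+1)N,\qquad\delta:=K^{-(t+2)M}.
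\]
Thus $K^M$ and $1/\delta$ are polynomial in $1/\eps$. In this proof, the constants in $O(\cdot)$ depend only on $\cN$, and entropies are taken to base $K$. Let $\cF$ be an $\eps$-packing of $F$.

We divide $F$ into \emph{arms}, one for each node and sign. For a source $s$, the arm $(s,\sigma)$ is the path of sign $\sigma$ in the splitter from $B_z$ to $(B_s,B'_s)$. Its \emph{heads} are $B_s^\sigma$ and $(B'_s)^\sigma$. For a non-source $v$, the arm $(v,\sigma)$ consists of its single \emph{head} $B_v^\sigma$, the pads of $(v,\sigma)$, and all neighbours of these vertices. The \emph{inputs} of an arm are those of its vertices which are inner vertices of main blocks.

The arms partition $V(F)$, and there are no edges between them. The inputs of $(s,\sigma)$ lie in $B_z$. The inputs of $(v,\sigma)$ lie in blocks $B_u$ with $u\in P^\sigma(v)$, because $Q(v)\subseteq P^-(v)$. For an input $x$, let $y(x)$ be its neighbour, and put $E_x:=\{(\varphi(y(x)),\varphi(x)):\varphi\in\cF\}$.

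\medskip
\textbf{Step 1: cleaning.}
A level $j<M$ is \emph{regular} for $\varphi\in\cF$ if
\begin{itemize}[nosep]
\item for every input $x$, level $j$ is not blocked for $(\varphi(y(x)),\varphi(x))\in E_x$, and
\item for every head $x$, the $j$th digit of $\varphi(x)$ lies in $[t,K-1-t]$.
\end{itemize}
At most $2^M(2t/K)^{\theta N}n\le2^{-N}n$ elements of $[n]$ have $\theta N$ or more of their first $M$ digits outside $[t,K-1-t]$. Together with Lemma~\ref{lem:spread} for $\ell=\theta N$, this shows that all but $\eps n^2/4$ members of $\cF$ have at most $t\theta N$ irregular levels.

A \emph{request} for an arm assigns a cell $J_x$ of level at most $M$ to each head and each input $x$ of the arm. A member $\varphi\in\cF$ \emph{meets} the request if
\begin{itemize}[nosep]
\item $\varphi(x)\in J_x$ for each head $x$, and
\item $\varphi(y(x))$ has at least $\delta n$ $E_x$-neighbours in $J_x$ for each input $x$.
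\end{itemize}
Note that we do not require $\varphi(x)\in J_x$ when $x$ is an input. A request is \emph{popular} if at least $\delta n^2$ members of $\cF$ meet it. There are at most $t(2K^M)^t$ requests, so at most $\eps n^2/4$ members meet an unpopular one. Hence there is $\cF'\subseteq\cF$ of size at least $\eps n^2/2$ such that every $\varphi\in\cF'$ has at most $t\theta N$ irregular levels and meets only popular requests.

\begin{claim}\label{cl:assign}
Suppose that cells $J_x$ can be assigned to all heads and inputs so that they are disjoint and increasing along each main or partner block, and so that the resulting request for each arm is popular. Then $\cF$ generates $\mathrm{poly}(\eps)n^{|V(F)|}$ placements.
\end{claim}
\begin{proof}
Fix an arm, and let $F_0$ be the arm without its inputs. The members of $\cF$ meeting its request restrict to a $\delta$-packing of $F_0$. This packing generates $\mathrm{poly}(\delta)n^{|V(F_0)|}$ placements of $F_0$. Indeed, for a source, $F_0$ is a single edge, and for any other node Lemma~\ref{lem:leaves} applies, with the head as $c$.

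In each of these placements, every vertex has the same image as in some member meeting the request. So each head $x$ lies in $J_x$, and each input $x$ can be added inside $J_x$ in at least $\delta n$ ways. Make these choices independently for all arms. The resulting map is increasing on the pads by construction, and on the other blocks by the order of the cells.
\end{proof}

\textbf{Step 2: looking for an assignment.}
Fix $\varphi\in\cF'$. We go through the nodes in order. For each node $v$ we choose a regular level $j_v$, and for each inner vertex $x\in B_v$ we choose a child $J_x$ of the level-$j_v$ cell of $\varphi(x)$. By regularity, $\varphi(y(x))$ then has at least $\delta n$ $E_x$-neighbours in $J_x$. Since $\varphi\in\cF'$, this has the following consequence.
\begin{itemize}
\item[($*$)] A request is popular if it uses the chosen cells for its inputs, and a cell containing $\varphi(x)$ for each head $x$.
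\end{itemize}

Say that $v$ is \emph{split} at level $j$ if $\varphi(B_v)$ is not contained in one cell of level $j$. In this case $\varphi(B_v^-)$ and $\varphi(B_v^+)$ lie in different level-$j$ cells. If $j$ is also regular, then at least $t$ children follow the one containing $\varphi(B_v^-)$, and at least $t$ children precede the one containing $\varphi(B_v^+)$. So the inner vertices can be given children of their own level-$j$ cells, in increasing order and strictly between these two children. We call this the \emph{standard choice}.

For a source $s$, let $j_s$ be the first regular level which is at least $N$ or at which $s$ is split. It exists because $M\ge 2N$. If $s$ is split at level $j_s$, make the standard choice. Otherwise, give the inner vertices of $B_s$ any increasing sequence of children of their common cell. The heads of $(s,\pm)$ will be treated at the end.

Now let $v$ be a non-source node. The inputs of its two arms already have their cells. For $j<M$, let $S_j^\sigma$ be the set of all $d$ for which we get a popular request for $(v,\sigma)$ by giving its head child number $d$ of the level-$j$ cell of $\varphi(B_v^\sigma)$. By ($*$), $S_j^\sigma$ contains the $j$th digit of $\varphi(B_v^\sigma)$. Let $j_v$ be the first regular level $j$ at which $v$ is split or
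\[
\max S_j^+-\min S_j^-\ge t.
\]
If $v$ is split at level $j=j_v$, make the standard choice and give each head the child containing its image. Otherwise, give the heads the children numbered $\min S_j^-$ and $\max S_j^+$, and give the inner vertices increasing children between these. In both cases the requests for $(v,-)$ and $(v,+)$ are popular. If there is no such level, we stop, put $j_v:=M$, and say that the search \emph{fails at $v$}.

Suppose that all nodes have been treated. In particular, the inputs in $B_z$ have their cells. For each source $s$, we look for a level $j<N$ and a popular request for $(s,-)$ which uses these input cells, and in which each of the two heads $x$ gets a child of the level-$j$ cell of $\varphi(x)$ lying strictly to the left of the child containing $\varphi(x)$. We do the same for $(s,+)$, with ``right'' in place of ``left''. If no such request exists for $(s,\sigma)$, the search \emph{fails at $(s,\sigma)$}.

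If the search does not fail, we have an assignment as in Claim~\ref{cl:assign}. Only the order in $B'_s$ and $B_s$ remains to be checked. In $B_s'$, the first vertex has moved left and the last has moved right. In $B_s$, the cells of the inner vertices lie either between $\varphi(B_s^-)$ and $\varphi(B_s^+)$, or inside a cell of level $j_s\ge N$ containing all of $\varphi(B_s)$. In either case they lie between the cells of the two heads. It therefore suffices to show that the search succeeds for some $\varphi\in\cF'$.

\medskip
\textbf{Step 3: failure gives an entropic solution.}
Suppose that the search fails for every $\varphi\in\cF'$. For each node $v$ reached by the search, let $m_v$ be the last regular level below $j_v$, or $0$ if there is none. Then $v$ is not split at level $m_v$. Let $Z_v$ be the level-$m_v$ cell containing $\varphi(B_v)$. The \emph{transcript} of $\varphi$ consists of:
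\begin{enumerate}[label=(\roman*),nosep]
\item the place of failure, the set of irregular levels, and the levels $j_v$;
\item the digits of all $\varphi(x)$ at the irregular levels and at the levels $m_v$, and the child numbers of the cells chosen for the inputs;
\item for each non-source $v$ reached and each regular $j<m_v$, the numbers $d-\min S_j^-$ and $\max S_j^+-d$, where $d$ is the common $j$th digit of $\varphi(B_v)$.
\end{enumerate}
The numbers in (iii) lie in $\{0,\dots,t-1\}$, since $j<j_v$. So the number of transcripts is at most
\[
O(1)\cdot2^M(M+1)^t\cdot K^{t(t\theta N+t)+t}\cdot t^{2tM}=K^{O(\theta N)},
\]
by the choice of $K$ and $C_1$. As $\eps\ge K^{-\theta N}$, some $K^{-O(\theta N)}n^2$ members of $\cF'$ share a transcript. Choose $\varphi$ uniformly among them. The levels $j_v,m_v$ are now constants, and the cells $Z_v$ are random variables. Since $\cF$ is a packing, for every edge $xy$ and all $i,j\le M$ we have
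\begin{equation}\label{eq:pair}
h\big(\text{level-$i$ cell of }\varphi(x),\ \text{level-$j$ cell of }\varphi(y)\big)\ge i+j-O(\theta N).
\end{equation}

Each level $j$ with $m_v\le j<j_v$ is irregular or equal to $m_v$. By (ii), $Z_v$ therefore determines the cells chosen for the inner vertices of $B_v$.

We claim that for a non-source $v$ and either sign $\sigma$, the cell $Z_v$ is a function of $(Z_u)_{u\in P^\sigma(v)}$. These variables determine the input cells of the arm $(v,\sigma)$, and we can then recover the first $m_v$ digits of $\varphi(B_v)$ one at a time. At an irregular level, the digit is given by (ii). At a regular level $j$, the earlier digits and the input cells determine $S_j^\sigma$, and the digit is then given by (iii).

Clearly $h(Z_v)\le m_v$. For a source $s$ we have $m_s<N$, so (E1) holds. For $u\in Q(v)$, applying \eqref{eq:pair} to the edge in (F4) gives $h(Z_u,Z_v)\ge m_u+m_v-O(\theta N)$, and so $I(Z_u;Z_v)=O(\theta N)$.

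Suppose that the failure occurs at a node $v$. Then $m_v\ge M-t\theta N-1$, and \eqref{eq:pair} gives $h(Z_v)\ge(k+1)N-O(\theta N)$. But $Z_v$ is a function of the $k$ source variables, so $h(Z_v)\le kN$. This is impossible for small $\theta$.

So the failure occurs at some $(s,\sigma)$, and all the variables $Z_v$ are defined. Let $Y_j$ be the pair of level-$j$ cells containing the images of the two heads of this arm. For $j<N$, the variables $Y_j$ and $Z_z$ determine the set $S$ of pairs of children, identified with pairs of digits, which give a popular request. By ($*$), the actual pair $(d,d')$ of $j$th digits belongs to $S$. Since the search failed, no member of $S$ is smaller than $(d,d')$ in both coordinates (or larger, if $\sigma=+$). For each value of $d-d'$, at most one member of $S$ has this property. So there are at most $2K$ possibilities for $(d,d')$, and
\[
h(Y_N\mid Z_z)\le N\log_K(2K)\le(1+\theta)N.
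\]
On the other hand, the two heads are adjacent, so $h(Y_N)\ge2N-O(\theta N)$ by \eqref{eq:pair}. It follows that $h(Z_z)\ge N-O(\theta N)$. Thus the variables $Z_v$ form an entropic solution with loss $O(\theta)$. For small $\theta$, this contradicts our assumption on $\cN$.
\end{proof}

\section{Proof of Theorem \ref{thm:word}}

We encode group elements as in the partial Dowling geometries of K\"uhne and Yashfe \cite{KY}, who also use Kharlampovich's group in this way. Yashfe \cite{Yashfe} excludes approximate entropic representations by means of a Desargues-type theorem. We use instead an entropy count on a planar diagram.

Include the words $ss^{-1}$ and $s^{-1}s$ among the relators, for every generator $s$. Let $\Sigma_0$ be the set of all contiguous subwords of $w$ and of the relators, including the empty word $e$. The \emph{symbols} are the elements of $\Sigma_0$ and three new objects $a,f,g$. The \emph{rules} are the following triples of symbols:
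\begin{itemize}[nosep]
\item $(p,q,pq)$, whenever $p$, $q$ and their concatenation $pq$ lie in $\Sigma_0$;
\item $(r,e,e)$, for every relator $r$;
\item $(w,a,f)$, $(a,w,g)$, $(e,a,a)$ and $(a,e,a)$.
\end{itemize}
A \emph{move} on a string of symbols replaces two consecutive symbols $p,q$ by $r$, or $r$ by $p,q$, where $(p,q,r)$ is a rule. Moves can expand a symbol in $\Sigma_0$ into its letters, append $e$, and insert or delete a relator in front of any symbol in $\Sigma_0$. So if $w=1$ in $\Gamma$, the symbol $w$ can be turned into $e$. Then $f$ can be turned into $g$, by way of
\begin{equation}\label{eq:moves}
f\ \to\ (w,a)\ \to\cdots\to\ (e,a)\ \to\ a\ \to\ (a,e)\ \to\cdots\to\ (a,w)\ \to\ g.
\end{equation}

The network $\cN_w$ has seven sources $X_1,\dots,X_7$, followed by the nodes below. We write $P$ when $P^-=P^+$, and $Q$ is empty unless stated otherwise.
\begin{enumerate}[label=(N\arabic*)]
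\item For each symbol $p$ and distinct $i,j\in[5]$, a node $p_{ij}$ with $P=\{X_i,X_j\}$ and $Q=\{X_j\}$.
\item A \emph{check node} with $P^-=\{U\}$ and $P^+=S$ for each of the pairs
\[
(U,S)=(r_{il},\{p_{ij},q_{jl}\}),\qquad(p_{ij},\{r_{il},q_{jl}\}),\qquad(X_j,\{f_{ij},g_{ij}\}),
\]
where $(p,q,r)$ is a rule and $i,j,l\in[5]$ are distinct.
\item A node $V_5$ with $P=\{X_1,\dots,X_5\}$. Then, for $i=5,4,3,2$, a node $Y_i$ with $P=\{V_i\}$, and a node $V_{i-1}$ with $P=\{V_i,Y_i\}$ and $Q=\{Y_i\}$.
\item Let $T_1,\dots,T_m$ be a list of $X_7$, the nodes in (N1) and (N2), and $Y_2,\dots,Y_5,V_1$. Put $C_0:=X_6$. For $i=1,\dots,m$, add a node $C_i$ with $P=Q=\{C_{i-1},T_i\}$. The sink is $C_m$.
\end{enumerate}

\begin{lemma}
If $w\ne1$ in $\Gamma$, then $\cN_w$ has a linear solution with loss $\eta$ for every $0<\eta<1$.
\end{lemma}
\begin{proof}
Solvable groups are amenable. So by F\o lner's criterion there is a nonempty finite set $\Phi\subseteq\Gamma$, of size $D$ say, such that for each $p\in\Sigma_0$ at most $\eta D$ elements $\gamma\in\Phi$ have $p\gamma\notin\Phi$. Let $(b_\gamma)_{\gamma\in\Phi}$ be the standard basis of $\mathbb Q^D$. For $p\in\Sigma_0$, let $\rho(p)$ be the matrix sending $b_\gamma$ to $b_{p\gamma}$ if $p\gamma\in\Phi$, and to $0$ otherwise. Let $\rho(a)$ be diagonal with distinct integer entries $a_\gamma$, and put $\rho(f):=\rho(w)\rho(a)$ and $\rho(g):=\rho(a)\rho(w)$.

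For every rule $(p,q,r)$, the matrix $\rho(p)\rho(q)-\rho(r)$ has rank at most $\eta D$. Indeed, it is zero for the rules involving $a$, and for the other rules it annihilates $b_\gamma$ whenever $q\gamma\in\Phi$. Also, $\rho(f)-\rho(g)$ sends $b_\gamma$ to $(a_\gamma-a_{w\gamma})b_{w\gamma}$ whenever $w\gamma\in\Phi$. As $w\ne1$, its rank is at least $D':=\lceil(1-\eta)D\rceil$.

Give $p_{ij}$ the space spanned by the $D$ independent entries of $\pi^p_{ij}:=\xi_i-\rho(p)\xi_j$. For every rule $(p,q,r)$ we have
\[
\pi^r_{il}-\pi^p_{ij}-\rho(p)\pi^q_{jl}=\big(\rho(p)\rho(q)-\rho(r)\big)\xi_l,
\qquad\text{and also}\qquad
\pi^g_{ij}-\pi^f_{ij}=\big(\rho(f)-\rho(g)\big)\xi_j.
\]
Hence, for every pair $(U,S)$ in (N2), the space $W_U\cap\sum_{u\in S}W_u$ has dimension at least $D'$. We give this space to the check node. Give $V_i$ the span of the entries of $\xi_1,\dots,\xi_i$, and give $Y_i$ the span of the entries of $\xi_i$. Then (L2) holds for (N1)--(N3).

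For each $i\in[m]$, choose a vector $\lambda_i$ of $D'$ independent forms in $W_{T_i}$. Let $\lambda_0$ consist of the first $D'$ entries of $\xi_6$. For $i\ge1$, give $C_i$ the span of the entries of $\lambda_0+\dots+\lambda_i$. No $W_{T_i}$ involves $\xi_6$. So $W_{C_i}$ has dimension $D'$ and meets each of $W_{T_i}$ and $W_{C_{i-1}}$ trivially, which gives (L2) for (N4). Finally, every nonzero form in $W_{C_m}$ involves both $\xi_6$ and $\xi_7$, which gives (L3).
\end{proof}

\begin{lemma}
If $w=1$ in $\Gamma$ and $\eta$ is small enough, then $\cN_w$ has no entropic solution with loss $\eta$.
\end{lemma}
\begin{proof}
Suppose that there is such a solution. We denote each random variable by the name of its node, and measure entropy in units of $N$. Write $x\lesssim y$ if $x\le y+O(\eta)$, where the implicit constant depends only on $w$.

By (N4), we have
\[
h(C_i)+h(C_{i-1})\lesssim h(C_i,C_{i-1})\le h(T_i)+h(C_{i-1}),
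\]
so $h(C_i)\lesssim h(T_i)$. In the same way, $h(C_i)\lesssim h(C_{i-1})$. As $h(C_m)\gtrsim1$, it follows that $h(T_i)\gtrsim1$ for all $i$. By (N3), $h(V_i)\ge h(V_{i-1},Y_i)\gtrsim h(V_{i-1})+1$. Therefore
\begin{equation}\label{eq:indep}
h(X_1,\dots,X_5)\gtrsim5.
\end{equation}
By (N1), $h(p_{ij})+h(X_j)\lesssim h(p_{ij},X_j)\le h(X_i,X_j)\le1+h(X_j)$. Since $h(p_{ij})\gtrsim1$, all these inequalities are tight up to $O(\eta)$. Hence
\begin{equation}\label{eq:edge}
h(p_{ij})\lesssim1\qquad\text{and}\qquad h(X_i\mid p_{ij},X_j)\lesssim0.
\end{equation}
If $T$ is the check node of $(U,S)$, then $T$ is a function of $U$ and also of $S$. So
\begin{equation}\label{eq:check}
h(U\mid S)\le h(U\mid T)=h(U)-h(T)\lesssim0.
\end{equation}

Next, we turn the moves in \eqref{eq:moves} into a plane graph. Start with one edge labelled $f$, directed from left to right. At every stage, the lower boundary of the drawing is a directed path spelling the current string. For a move replacing $r$, on an edge $xx''$, by $p,q$, draw below this edge a new vertex $x'$ and edges $xx',x'x''$ labelled $p,q$. For a move replacing $p,q$, on edges $xx',x'x''$, by $r$, draw below them a new edge $xx''$ labelled $r$. The last edge drawn has label $g$ and the same ends as the first edge.

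We obtain a loopless planar multigraph on a vertex set $V$. Fix a proper colouring $c:V\to[5]$. The three vertices involved in any move are pairwise adjacent, so they have distinct colours.

\begin{claim}\label{cl:box}
There are random variables $(\widetilde X_x)_{x\in V}$ of joint entropy $\gtrsim|V|$ such that, for any vertices $x_1,\dots,x_p$ of distinct colours, $(\widetilde X_{x_1},\dots,\widetilde X_{x_p})$ has the same distribution as $(X_{c(x_1)},\dots,X_{c(x_p)})$.
\end{claim}
\begin{proof}
For a tuple of random variables, let $\Delta$ be the sum of their entropies minus their joint entropy. If the tuple consists of a variable $Z$ and further variables $\mathbf Z$, then $\Delta(Z,\mathbf Z)=\Delta(\mathbf Z)+I(Z;\mathbf Z)$. Replace $Z$ by $|V|$ independent samples from its conditional distribution given $\mathbf Z$. The new tuple has
\[
\Delta=\Delta(\mathbf Z)+|V|\cdot I(Z;\mathbf Z)\le|V|\cdot\Delta(Z,\mathbf Z).
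\]
Start from $(X_1,\dots,X_5)$, for which $\Delta=O(\eta)$ by \eqref{eq:indep} and (E1), and apply this operation to $X_1,\dots,X_5$ in turn. At the end $\Delta=O(\eta)$ still holds, and any choice of one sample of each $X_i$ has the original joint distribution. Give the vertices of colour $i$ distinct samples of $X_i$. Discarding the unused samples does not increase $\Delta$, and each sample has entropy $\gtrsim1$.
\end{proof}

By (E2), $p_{ij}$ is a function of $(X_i,X_j)$. To an edge $xx'$ labelled $p$, attach the variable obtained by evaluating the function $p_{c(x)c(x')}$ at $(\widetilde X_x,\widetilde X_{x'})$. By Claim~\ref{cl:box}, the bounds \eqref{eq:edge} and \eqref{eq:check} apply to the variables on each edge, on the triangle of each move, and on the two parallel edges $f,g$. Let $\mathbf E$ be the tuple of all edge variables.

We bound $h(\mathbf E)$ by exposing the edges in the order in which they were drawn. The first edge contributes $\lesssim1$. A move replacing $p,q$ by $r$ contributes $\lesssim0$, by \eqref{eq:check}. A move replacing $r$ by $p,q$ contributes $\lesssim1$ for the edge $q$, and then $\lesssim0$ for the edge $p$, again by \eqref{eq:check}. There are $|V|-2$ moves of the latter kind, so $h(\mathbf E)\lesssim|V|-1$.

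On the other hand, $\mathbf E$ nearly determines all the vertex variables. The variable at the right end of the first edge has entropy $\lesssim0$ given the edges $f,g$, by \eqref{eq:check}. Take the remaining vertices in order of creation, beginning with the left end. Each has an outgoing edge to a vertex already considered, so by \eqref{eq:edge} it contributes $\lesssim0$. Thus
\[
|V|\lesssim h\big((\widetilde X_x)_{x\in V}\big)\lesssim h(\mathbf E)\lesssim|V|-1,
\]
which is false for small $\eta$.
\end{proof}

The two lemmas prove Theorem~\ref{thm:word}.

\section{Concluding remarks}\label{sec:remarks}

No group theory is needed to obtain a single counterexample to the Gishboliner--Tomon conjecture. Take the network with two sources $s_1,s_2$ and a sink $z$, where $P^\pm(z)=\{s_1,s_2\}$ and $Q(z)=\emptyset$. Taking $D=1$ and letting $W_z$ be spanned by $\xi_1+\xi_2$ gives a linear solution with arbitrarily small loss. By Theorem~\ref{thm:network}(a), the corresponding forest has no polynomial removal lemma.

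Our forests are disconnected, and the proof of Proposition~\ref{prop:partite} uses this when it embeds the arms independently. We do not know whether Theorem~\ref{thm:main} holds for ordered trees, or for ordered paths.

The statement $\kappa(H)<\infty$ asserts the existence of one constant which works for all finite graphs, so it lies in the class $\Sigma^0_2$ of the arithmetical hierarchy. It would be interesting to know whether it is complete for this class.

\end{document}
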